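# Equilibrium states, laminarity and periodic points for Hénon-like maps and Kähler automorphisms in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Hénon-like maps with a dominant dynamical degree, regular polynomial automorphisms of $\mathbb C^k$, and automorphisms of compact Kähler manifolds with simple action on cohomology. With no hyperbolicity assumption, we prove that they are strongly positively recurrent and that all their measures of large entropy lie in one homoclinic class. This gives unique, exponentially mixing equilibrium states for an explicit open set of Hölder potentials. We also prove that the Green currents are laminar in every codimension, and that saddle periodic points equidistribute exponentially fast in every dimension. The main estimate also applies to entropy-hyperbolic $C^\infty$ diffeomorphisms.

## 1. Introduction

### 1.1. Setting

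We study three classes of invertible holomorphic maps $f$ in dimension $k$. Each comes with an integer $1\le p\le k-1$, numbers $d>\delta\ge1$, and a compact invariant set $K$.

**(I)** Hénon-like maps of $D=M\times N\subset\mathbb C^p\times\mathbb C^{k-p}$, as in [BDR1], with main degree $d$ and $\delta:=\max(d^+_{p-1},d^-_{k-p-1})<d$. Here $K$ is the set of points whose full orbit is defined.

**(II)** Regular (Hénon–Sibony) polynomial automorphisms of $\mathbb C^k$. If $d_\pm=\deg f^{\pm1}$, then $d=d_+^p=d_-^{k-p}$ and $\delta=\max(d_+^{p-1},d_-^{k-p-1})$. Here $K$ is the set of points with bounded orbit.

**(III)** Automorphisms of a compact Kähler manifold $X=K$ with simple action on cohomology. That is, $d=d_p$ is a simple eigenvalue of $f^*$ on $\bigoplus_qH^{q,q}$, and the largest modulus $\delta$ of the other eigenvalues is less than $d$.

Hénon maps of $\mathbb C^2$ and positive entropy automorphisms of Kähler surfaces have $\delta=1$. Each class is stable under iteration and under inversion, which exchanges $p$ and $k-p$. There are Green currents $T^-$ and $T^+$, of bidimensions $(p,p)$ and $(k-p,k-p)$. The probability measure $\mu=T^+\wedge T^-$ is mixing, and $h(\mu)=h_{\rm top}(f|_K)=\log d$ [DS1, S, DS3].

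For continuous $\phi:K\to\mathbb R$, let $P(\phi)=\sup_\nu\,(h(\nu)+\int\phi\,d\nu)$, over invariant probability measures on $K$. The maximizers are the *equilibrium states*. Call $\phi$ **admissible** if all its equilibrium states have entropy greater than $\log\delta$. Comparison with $\mu$ shows that this holds whenever
$$\max\phi-\min\phi<\log(d/\delta).$$

The *$(\lambda,\varepsilon)$-Pesin block* with constant $C$ is the set of points $x$ along whose orbit there is a splitting $E^s\oplus E^u$ with
$$\|Df^j|_{E^s(f^tx)}\|,\ \|Df^{-j}|_{E^u(f^tx)}\|\le Ce^{-\lambda j+\varepsilon|t|}\qquad(j\ge0,\ t\in\mathbb Z).$$
Following Buzzi, Crovisier and Sarig [BCS3], $f$ is *strongly positively recurrent* (SPR) for $\phi$ if there is $\lambda>0$ with the following property. For every $\varepsilon>0$ there are a $(\lambda,\varepsilon)$-Pesin block $\Lambda$ and $\tau>0$ such that $\nu(\Lambda)>\tau$ for every ergodic $\nu$ with $h(\nu)+\int\phi\,d\nu>P(\phi)-\tau$.

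Two ergodic hyperbolic measures $\nu_1,\nu_2$ are *homoclinically related* if $W^u(x_1)$ meets $W^s(x_2)$ transversally for all $x_i$ in sets of positive $\nu_i$-measure, and likewise with the indices exchanged.

### 1.2. Previous results

*Statistical properties.* Exponential mixing of $\mu$ is known in these settings; see [DNS, BD] and their references. Bianchi and Dinh proved the central limit theorem in (II) and (III) [BD]. For uniqueness of the measure of maximal entropy, see [BLS, C, Du, dTD, LZ3]. Hyperbolicity of measures of large entropy goes back to de Thélin [dT], and their supports are studied in [BBR, Bo]. Equilibrium states are well understood for endomorphisms of $\mathbb P^k$ [UZ, BD]. To my knowledge, neither their uniqueness nor the SPR property was known for general Hénon maps of $\mathbb C^2$.

*Laminarity.* In dimension two, see [BLS, C, Du]. In higher dimension the Green currents were known to be woven, and laminar in codimension one, in algebraic settings [D, dTD, DS4]. The same statement for class (I) is the main result of [BDR1].

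*Periodic points.* Equidistribution without a rate is due to [BLS] for Hénon maps, to Dinh and Sibony for (II) [DS4], and to Luo and Zhou for (I) and (III) [LZ1, LZ2]. De Thélin, Dinh and Kaufmann obtained an exponential rate for Hénon maps of $\mathbb C^2$ [dTDK].

*Strong positive recurrence.* It holds for $C^\infty$ diffeomorphisms of real surfaces with positive entropy [BCS2, BCS3]; see [LuY] for potentials and [DL] for strongly entropy-expanding maps. Burguet, Liao and Tong treat any dimension when the entropy exceeds the second largest exterior growth rate [BLT]. Such a condition on the derivative excludes Hénon maps, for which $\mu$ has a double real exponent at least $\log d$.

### 1.3. Results

In Theorems A, B and C, $f$ belongs to (I), (II) or (III).

**Theorem A.**
1. Every ergodic measure of entropy greater than $\log\delta$ is hyperbolic and homoclinically related to $\mu$.
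2. The map $f$ is SPR for every admissible potential.
3. An admissible Hölder potential $\phi$ has a unique equilibrium state. This measure is Bernoulli and has the same support as $\mu$. Hölder observables satisfy exponential decay of correlations, large deviations and the almost sure invariance principle, in the forms stated in [BCS3]. For Hölder $\psi$, the function $t\mapsto P(\phi+t\psi)$ is real analytic near $0$.

When $\delta=1$, the only potentials left out are those having an equilibrium state of zero entropy.

**Theorem B.** The currents $T^\pm$ are laminar. That is, $T^-=\int[Z]\,dm(Z)$, where the $Z$ are $p$-dimensional complex manifolds, any two of which meet in a set that is open in both. The $Z$ are exponentially contracted by $f^{-1}$. Near $K$ they are open subsets of discs, and the discs of size less than $\rho$ carry mass $O(\rho^\alpha)$ for some $\alpha>0$. The symmetric statement holds for $T^+$.

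**Theorem C.** There are $\theta<1$ and sets $P_n\subset\operatorname{supp}\mu$ of saddle fixed points of $f^n$ such that
$$\Big|d^{-n}\sum_{x\in P_n}\psi(x)-\int\psi\,d\mu\Big|\le C\theta^n\|\psi\|_{C^1}.$$
Suppose that $f^n$ has finitely many fixed points, as is always the case in (I) and (II). Then those outside $P_n$ have total multiplicity $O(\theta^nd^n)$. So the same estimate holds for all fixed points of $f^n$, and for all saddle ones.

The last result concerns a real class.

**(IV)** $C^\infty$ diffeomorphisms of a closed manifold $X=K$ of real dimension $k$ such that, for some $1\le p\le k-1$,
$$\log\delta:=\max\big(H^{p-1}(f),H^{k-p-1}(f^{-1})\big)<h_{\rm top}(f)=:\log d.$$
Here $H^j$ is Buzzi's uniform dimensional entropy:
$$H^j(f)=\lim_{r\to\infty}\lim_{\varepsilon\to0}\limsup_{n\to\infty}\tfrac1n\log\sup_{\|\sigma\|_r\le1}s\big(n,\varepsilon,\sigma([0,1]^j)\big).$$
The number $s(n,\varepsilon,Y)$ is the largest cardinality of an $(n,\varepsilon)$-separated subset of $Y$. The norm $\|\sigma\|_r=\max_{1\le i\le r}\|D^i\sigma\|_\infty$ is computed in a fixed isometric embedding. Class (IV) contains the *entropy-hyperbolic* $C^\infty$ diffeomorphisms of [Bu2].

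**Theorem D.** A map of class (IV) is SPR for every admissible potential. An admissible Hölder potential, for instance $0$, has finitely many ergodic equilibrium states.

### 1.4. Method

In [BDR1], excess volume in the Grassmann bundle is shown to be governed by a lower dynamical degree. We prove a version of this principle along individual orbits. Whenever the iterates of a $p$-dimensional disc have lost expansion in some direction, their Yomdin charts have almost rank $p-1$, and so they create orbits at rate at most $\delta$. Sections 2–4 prove this, and the theorems follow from it. Combining Yomdin theory with times of weak expansion is an idea of [BCS2]. The passage from SPR to limit theorems is imported from [BCS3].

## 2. Volume estimates

In this section $f$ is holomorphic. We write $\mathrm d$ for the exterior derivative. The letter $\delta_1$ denotes an arbitrary number in $(\delta,d)$, and constants may depend on it.

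### 2.1. A common framework

In case (I), choose convex open sets $M''\Subset M'\Subset M$ and $N''\Subset N'\Subset N$ with $f^{-1}(D)\subset M''\times N$ and $f(D)\subset M\times N''$. In case (II), let $G^\pm$ be the Green functions and $I^+$ the indeterminacy set. We use the following Kähler manifold $(X,\omega)$, closed set $A$, and open sets $K\subset U\Subset U'\subset A$.

| | $X$ | $A$ | $U$ and $U'$ |
|---|---|---|---|
| (I) | $M'\times N'$ | $M'\times\overline{N''}$ | the sets where $f^{\pm3}$, resp. $f^{\pm2}$, are defined |
| (II) | $\mathbb P^k\setminus I^+$ | $\overline{\{G^-\le3\}}$, which is compact | $\{G^\pm<1\}$ and $\{G^\pm<2\}$ |
| (III) | $X$ | $X$ | $X$ |

The set $K$ is the maximal invariant subset of $\overline{U'}$. If $x$ and $f^nx$ lie in $U$, so do the intermediate iterates. Put
$$U(n)=\{x: f^tx\in\overline U\text{ for }0\le t\le n\}.$$

A *current on $A$* is a strongly positive current on $X$, supported in $A$, of finite mass $\|S\|$. Push-forwards are restricted to $X$. A *test form* is a smooth form whose support meets $A$ in a compact set.

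In case (I), let $\zeta\ge0$ be a vertical cut-off function on $D$ equal to $1$ on $X$. Otherwise let $\zeta=1$. For $n\ge1$, $f^{n*}(\zeta\omega^j)$ is a test form, and
$$\|f^n_*S\|\le\langle S,f^{n*}(\zeta\omega^j)\rangle$$
for $S$ of bidimension $(j,j)$. In particular $\|f_*S\|\le C\|S\|$. We use three known facts.

**(F1)** If $S$ is a closed current on $A$ of bidimension $(j,j)$ with $j<p$, then $\langle S,f^{n*}(\zeta\omega^j)\rangle\le C\delta_1^n\|S\|$.

In (I) this follows from the definition of the degrees and their monotonicity [BDR2]. In (II) and (III) it is cohomological.

**(F2)** There are a finite-dimensional space $\mathcal H$ of closed test $(p,p)$-forms and a linear map $\mathcal L:\mathcal H\to\mathcal H$ such that $f^*\alpha-\mathcal L\alpha$ is the derivative of a test form. The number $d$ is a simple eigenvalue of $\mathcal L$, and the others have modulus at most $\delta$. Some positive form $\Theta\in\mathcal H$ satisfies $\langle S,f^*(\zeta\omega^p)\rangle\le C\langle S,\Theta\rangle$ for all closed $S$ on $A$. We normalize so that $\langle T^-,\Theta\rangle=1$.

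In (III), take the harmonic forms, with $\Theta$ a multiple of $\omega^p$. In (II), take $\mathcal H=\mathbb R\omega^p$. In (I), take $\mathcal H=\mathbb R\Theta$, where $\Theta$ is the pull-back of a smooth probability measure with compact support in $M'$. Then $f^*\Theta-d\,\Theta$ has zero integral on horizontal slices, so the Poincaré lemma gives it a vertical primitive. The inequality says that slice mass controls mass [DS1].

**(F3)** Let $S^{(i)}$ be closed currents on $A$ of bidimension $(p,p)$ and bounded mass, with $S^{(0)}=d^{-i}f^i_*S^{(i)}$ for all $i$. Then $S^{(0)}$ is a multiple of $T^-$. Moreover, $T^-\wedge d^{-j}f^{j*}\Theta\to\mu$.

These are the uniqueness and convergence theorems for Green currents: see [DS1] and [DNS, §4] for (I), [DS2, §5.5] for (II), and [DS3] for (III).

**Lemma 2.1.** There are $n_0$ and $C$ such that every current $S$ on $A$ of bidimension $(j,j)$ satisfies
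$$\|f^{n_0}_*S\|\le\delta_1^{n_0}\|S\|+C\|\mathrm dS\|\quad\text{if }j<p,$$
$$\|f_*S\|\le C\langle S,\Theta\rangle+\tfrac14\|S\|+C\|\mathrm dS\|\quad\text{if }j=p.$$

*Proof.* By (F1), choose $n_0$ so that $\langle S,f^{n_0*}(\zeta\omega^j)\rangle\le\frac12\delta_1^{n_0}\|S\|$ for closed $S$. Suppose the first inequality fails with $C=i$ for a current $S_i$ of mass one. Then $\|\mathrm dS_i\|\to0$. A weak limit is closed, has mass at most one, and contradicts the choice of $n_0$. The second inequality follows from (F2) in the same way. ∎

### 2.2. Mixed volumes

Let $B\subset\mathbb C^m$ be a ball with Euclidean form $\beta$. Let $g:B\to U'$ be holomorphic, and let $\chi\ge0$ be smooth with compact support in $B$. For $0\le t_1\le\dots\le t_j$, put
$$I_\chi(t_1,\dots,t_j)=\int\chi^2\beta^{m-j}\wedge\bigwedge_ig^*f^{t_i*}\omega .$$
The integral is over the set where $f^{t_j}g$ is defined and lies in $X$.

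**Lemma 2.2.** If $j<p$, then $I_\chi(t_1,\dots,t_j)\le C\delta_1^{t_j}$. If $j=p$, then
$$I_\chi(t_1,\dots,t_p)\le C\delta_1^{t_p-t_1}I_\chi(t_1,\dots,t_1)+C\delta_1^{t_p}.$$
The constants depend on $g$ only through a bound for $\|Dg\|$.

*Proof.* We use induction on $j$, for all $\chi$ and $\delta_1$ at once. The case $j=0$ is trivial. Put
$$S_t=f^t_*g_*\Big(\chi^2\beta^{m-j}\wedge\bigwedge_{t_i\le t}g^*f^{t_i*}\omega\Big),\qquad a_t=\|S_t\|.$$
Then $a_t$ is $I_\chi$ evaluated at the times $\min(t_i,t)$, and $a_{t+1}\le Ca_t$.

To obtain $\mathrm dS_t$, replace $\chi^2$ by $2\chi\,\mathrm d\chi$. We have $i\partial\chi\wedge\bar\partial\chi\le C\chi_1^2\beta$ for a larger cut-off $\chi_1$. The Cauchy–Schwarz inequality and the induction hypothesis give
$$\|\mathrm dS_t\|\le C\sqrt{a_t\,\delta_1^t}.\tag{2.1}$$

Let $t_*=0$ if $j<p$, and $t_*=t_1$ if $j=p$. For $t\ge t_*$ the current $S_t$ has dimension less than $p$. Fix $\delta_2>\delta_1$. If $(t,t+n_0]$ contains no $t_i$, then Lemma 2.1 and (2.1) give
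$$a_{t+n_0}\le\delta_2^{n_0}a_t+C\delta_1^t.$$
Cut $[t_*,t_j]$ into blocks of length $n_0$. At most $j+1$ blocks are exceptional or incomplete, and each costs a constant factor. Hence $a_{t_j}\le C\delta_2^{t_j-t_*}a_{t_*}+C\delta_2^{t_j}$. This suffices, since $a_0\le C$ and $\delta_2$ can be arbitrarily close to $\delta$. ∎

We also recall Gromov's counting argument [G1]. Let $Y\subset B$ be compact and $\varepsilon$ small. Let $E\subset g(Y)$ be $(n,\varepsilon)$-separated, with orbits staying $\varepsilon$-close to $U$ up to time $n$. Then
$$\#E\le C_\varepsilon\int\Big(\beta+\sum_{t\le n}g^*f^{t*}\omega\Big)^m.\tag{2.2}$$
The integral is over the points near $Y$ whose image stays in $U'$ up to time $n$. Indeed, $E$ gives disjoint balls of radius $\varepsilon/2$ centred on the graph of $(g,fg,\dots,f^ng)$. Lelong's inequality bounds the volume of the graph in each ball from below, independently of $n$.

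### 2.3. A dichotomy for discs

Let $W\subset U$ be an embedded holomorphic ball of dimension $p$, let $\chi$ be a cut-off on $W$, and put $S_n=f^n_*(\chi^2[W])$. Compare the next statement with [BBR].

**Proposition 2.3.** One of the following holds.

(a) $\|S_n\|=O(\delta_1^n)$ for every $\delta_1>\delta$.

(b) $\|S_n\|=O(d^n)$ and $d^{-n}S_n\to cT^-$ with $c>0$. Moreover,
$$d^{-t}S_t\wedge d^{-j}f^{j*}\Theta\to c\mu\quad\text{as }t,j\to\infty.\tag{2.3}$$

In case (b) we call $(W,\chi)$ **essential**.

*Proof.* Fix $\delta_1$. Put $\lambda=d/\delta_1$, $a_n=\delta_1^{-n}\|S_n\|$ and $A_n=1+\max_{i\le n}a_i$. Let $v_n\in\mathcal H^*$ be the restriction of $\delta_1^{-n}S_n$. By (2.1) and (F2),
$$v_{n+1}=\delta_1^{-1}\mathcal L^*v_n+O(\sqrt{A_n}).$$
Let $s_n$ be the norm of the component of $v_n$ on the dominant eigenline, and put $M_n=1+\max_{i\le n}s_i$. The complementary component is $O(\sqrt{A_n})$.

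Lemma 2.1 gives $a_{n+1}\le Cs_n+\frac14a_n+C\sqrt{A_n}$. Therefore $A_n\le CM_n$, and
$$|s_{n+1}-\lambda s_n|\le C\sqrt{M_n}.$$
If $(s_n)$ is bounded for every $\delta_1$, we are in case (a).

Otherwise, start at a time when $s_n$ reaches a sufficiently large record. From then on $s_{n+1}\ge\frac{1+\lambda}2s_n$, and $s_{n+1}/s_n=\lambda+O(s_n^{-1/2})$ with summable errors. So $A_n=O(\lambda^n)$, and $\lambda^{-n}v_n$ has a nonzero limit. By (2.1), every limit of $d^{-n}S_n$ is closed. By (F3) it equals $cT^-$, and $c>0$ is determined by $\lim\lambda^{-n}v_n$.

For (2.3), let $\psi$ be smooth with compact support, and put $R_{t,j}=d^{-t-j}f^j_*(\psi S_t)$. Lemma 2.2 gives $I_\chi(t,t+j,\dots,t+j)\le Cd^t\delta_1^j$. Using Cauchy–Schwarz for the term containing $\mathrm d\psi$, and (2.1) for the other term, we get
$$\|\mathrm dR_{t,j}\|\le C(\delta_1/d)^{j/2}$$
uniformly in $t$. The restrictions $w_{t,j}\in\mathcal H^*$ of $R_{t,j}$ thus satisfy $w_{t,0}=O(1)$ and
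$$w_{t,j+1}=d^{-1}\mathcal L^*w_{t,j}+O\big((\delta_1/d)^{j/2}\big).$$
They converge as $j\to\infty$, uniformly in $t$. We may therefore compute $\lim\langle R_{t,j},\Theta\rangle$ by letting $t\to\infty$ first. By (F3) the limit is $c\int\psi\,d\mu$. ∎

## 3. Tools from smooth ergodic theory

### 3.1. A closed model

The results we quote concern closed manifolds. The next lemma makes them available in cases (I) and (II).

**Lemma 3.1.** There is a $C^\infty$ diffeomorphism $\tilde f$ of a closed manifold containing $U$ as a submanifold, with the following properties.

(a) $\tilde f=f$ near $K$ in $U$. Over $K$, the bundle $TU$ has a continuous invariant complement that is contracted more strongly than every vector of $TU$.

(b) Every ergodic hyperbolic measure of $\tilde f$ homoclinically related to a measure on $K$ is carried by $K$.

*Proof.* Choose smooth maps $F_\pm:\mathbb C^k\to\mathbb C^k$ with $F_+=f$ near $\overline U$ and $F_-=f^{-1}$ near $f(\overline U)$. For small $\varepsilon_0>0$, put
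$$G(x,y)=(x',\,x-F_-(x')),\qquad x'=F_+(x)+\varepsilon_0y.$$
This is a diffeomorphism of $\mathbb C^{2k}$. It sends $(x,0)$ to $(fx,0)$ for $x\in U$, with normal derivative $O(\varepsilon_0)$. By the disc theorem, its restriction to a large ball extends to a diffeomorphism $G$ of the sphere $S^{4k}$.

Choose a neighbourhood $V$ of $K\times0$ that meets $\mathbb C^k\times0$ inside $U\times0$. Choose closed arcs $I_1\subset I_0\subset S^1$ with $0\in\operatorname{int}I_0\setminus I_1$. By convex interpolation of lifts, choose a smooth family $(g_z)_{z\in S^{4k}}$ of circle diffeomorphisms such that:

- $g_z(I_0)\subset I_0$ and $g_z(I_1)\subset\operatorname{int}I_1$ for all $z$;
- $g_z(I_0)\subset I_1$ for $z\notin V$;
- $g_z(s)=\varepsilon_0s$ for $z$ near $K\times0$ and $s$ near $0$.

Put $\tilde f(z,s)=(Gz,g_zs)$. Property (a) follows from domination.

The set $\mathcal T=S^{4k}\times I_1$ is a trapping region disjoint from $K$. An orbit that is backward asymptotic to $K$ lies in $U\times0\times0$ in the distant past. If its first coordinate never leaves $V$, the orbit lies in $K$. Otherwise it enters $\mathcal T$.

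Let $w\notin K$ be a recurrent point whose stable manifold meets $W^u(K)$. Then $w$ belongs to the attractor $\bigcap_i\tilde f^i\mathcal T$. So does $W^u(w)$, which therefore misses $W^s(K)$. This proves (b). ∎

By (a), local unstable manifolds, Pesin blocks and transverse heteroclinic points of $f$ in $K$ are also such for $\tilde f$. In cases (III) and (IV), put $\tilde f=f$ and $U=U'=X$.

### 3.2. Quoted results

From now on $Q=[0,1]^m$, with $m=2p$ in the holomorphic cases and $m=p$ in case (IV). Dimensions of planes and of submanifolds are complex in the holomorphic cases. An *$r$-cell* is a map $\sigma:Q\to U'$ with $\|\sigma\|_r\le1$. We extend potentials continuously to $\overline{U'}$, and write $\phi_n=\sum_{t<n}\phi\circ f^t$.

**(T1)** Entropy is upper semicontinuous [N]. Hence $h(\nu)=\inf_\psi(P(\psi)-\int\psi\,d\nu)$. Given $\varepsilon,\gamma>0$, for all large $L$, every $(L,\varepsilon)$-separated set $E\subset U(L)$ satisfies $\sum_Ee^{\phi_L}\le e^{L(P(\phi)+\gamma)}$. The last bound is Misiurewicz's proof of the variational principle, since the invariant measure it constructs is carried by $K$.

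**(T2)** [LY, Z] Let $\nu$ be ergodic. On almost every local unstable manifold, each set $Y$ of positive conditional measure satisfies $\lim_{\varepsilon\to0}\limsup_n\frac1n\log s(n,\varepsilon,Y)\ge h(\nu)$.

**(T3)** [Y, G2] Let $F:Q\to\mathbb R^l$ be $C^r$. Then $\{|F|\le1\}$ is covered by the images of at most $C(1+\|F\|_r)^{m/r}$ maps $\theta:Q\to Q$ with $\|\theta\|_r\le1$ and $\|F\circ\theta\|_r\le1$. Here $C=C(r,m,l)$.

**(T4)** [Y, Bu1] Given $\gamma>0$, for all large $r$ and then all small $\varepsilon$, there is $C$ with the following property. For an $r$-cell $\sigma$ and $y\in U(L)$, the $\sigma$-preimage of the Bowen ball $B_L(y,\varepsilon)$ is covered by at most $Ce^{\gamma L}$ maps $\theta:Q\to Q$ such that $\|D\theta\|\le1$ and $f^t\sigma\theta$ is an $r$-cell for $0\le t\le L$.

**(T5)** [BCS3, §§1.4–1.6] Each class of homoclinically related ergodic hyperbolic measures is carried by a *Borel homoclinic class* $\mathcal X$, which has a period. Suppose the diffeomorphism is SPR for a Hölder $\phi$ on $\mathcal X$, meaning that only measures on $\mathcal X$ are considered. Then $\phi$ has a unique equilibrium state on $\mathcal X$. It is the product of a Bernoulli scheme and a cyclic permutation whose order is the period. It satisfies large deviations, the almost sure invariance principle and, if the period is one, exponential decay of correlations. For Hölder $\psi$, the pressure of $\phi+t\psi$ on $\mathcal X$ is analytic near $t=0$.

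**Lemma 3.2.** An ergodic measure $\nu$ with $h(\nu)>\log\delta$ is hyperbolic, with $\dim E^u=p$. In the holomorphic cases, for almost every $x$, every small ball $W$ around $x$ in $W^u(x)$ is essential for a suitable cut-off.

*Proof.* Suppose $\dim E^u<p$. Then compact subsets of local unstable manifolds have entropy at most $\log\delta$. This follows from (2.2) and Lemma 2.2, or from the definition of $\delta$ in case (IV). It contradicts (T2). So $\dim E^u\ge p$, and symmetrically $\dim E^s\ge k-p$.

Take $\chi=1$ near a compact set $Y\subset W$ of positive conditional measure. In case (a) of Proposition 2.3, Lemma 2.2 and (2.2) would again bound the entropy of $Y$ by $\log\delta$. ∎

## 4. The main estimate

In Sections 4 and 5, $f$ belongs to any of the four classes. Let $\Gamma\ge2$ bound $\|Df^{\pm1}\|$ on $U'$, and put $\tau_L=\Gamma^{-4kL}$. For a cell $\sigma$, define
$$J\sigma=\max_{b_1<\dots<b_p}|\partial_{b_1}\sigma\wedge\dots\wedge\partial_{b_p}\sigma|.$$
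In the holomorphic cases the exterior product is taken **over $\mathbb C$**.

**Lemma 4.1.** Given $\gamma>0$, for all large $r$ and all small $\varepsilon$ there is $C$ such that, for every $r$-cell $\sigma$ and every $L$,
$$s\big(L,\varepsilon,\ \sigma\{J\sigma\le\tau_L\}\cap U(L)\big)\le C\delta^Le^{\gamma L}.$$

*Proof.* Write $\tau=\tau_L$. We may assume that $L$ is large and, after a bounded subdivision, that $\sigma$ takes values well inside a chart.

*Reduction to polynomials.* The $p\times p$ minors of the $k\times m$ matrix $D\sigma$ form a map with bounded $C^{r-1}$ norm. Apply (T3) to this map divided by $C\tau$. We cover $\{J\sigma\le\tau\}$ by $C\tau^{-m/(r-1)}$ maps $\theta$, on whose images all the minors are $O(\tau)$. By the Cauchy–Binet formula, $J(\sigma\theta)=O(\tau)$ on all of $Q$.

Cut $Q$ into cubes of side comparable to $\tau^{1/(r-1)}$, and rescale each of them to $Q$. On each, $\sigma\theta$ is within $O(\tau)$ in $C^1$ of its Taylor polynomial $g$ of degree $r-2$. Thus $Jg=O(\tau)$ on $Q$, and the nonconstant coefficients of $g$ are $O(\tau^{1/(r-1)})$.

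For large $r$ there are at most $C\tau^{-2m/(r-1)}\le Ce^{\gamma L/2}$ such polynomials. Since $\Gamma^L\tau\to0$, it suffices to bound by $C\delta^Le^{\gamma L/2}$ the size of an $(L,\varepsilon/2)$-separated subset of $g(Q)$ whose orbits stay close to $U$.

*Holomorphic cases.* Regard $g$ as a holomorphic polynomial on a fixed ball $B\subset\mathbb C^m$ containing $Q$. Its image is small, so it lies in $U'$. Its $p\times p$ minors are polynomials of bounded degree that are $O(\tau)$ on $Q$, hence on $B$. The same holds for larger minors, by Laplace expansion.

Expand the integral in (2.2). A term with at least $p$ factors $g^*f^{t*}\omega$ is $O(\Gamma^{2mL}\tau^2)=O(1)$. Every other term is $O(\delta_1^L)$ by Lemma 2.2. There are $(L+2)^m$ terms, so we conclude by taking $\delta_1$ close to $\delta$.

*Case (IV).* The semialgebraic set $Y=g(Q)$ has bounded complexity and $p$-dimensional volume $O(\tau)$. Up to a set of dimension less than $p$, it is a union of boundedly many $C^1$ graphs of bounded slope over open subsets of coordinate $p$-planes [Ku]. The base of such a graph contains no ball of radius $C\tau^{1/p}$. Lifting a shortest segment to the boundary of the base shows that each point of the graph is within $C\tau^{1/p}$ of its frontier.

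So $Y$ lies within $C\tau^{1/p}$ of a compact semialgebraic set of dimension less than $p$ and bounded complexity. By the algebraic lemma [G2], that set is covered by boundedly many maps $[0,1]^{p-1}\to X$ of $C^r$ size at most one. Since $\Gamma^L\tau^{1/p}\to0$, the definition of $H^{p-1}(f)$ gives the bound for large $r$. ∎

**Lemma 4.2.** A potential $\phi$ is admissible if and only if, for some $q>1$,
$$\kappa:=P(\phi)-\tfrac1qP(q\phi)-\big(1-\tfrac1q\big)\log\delta>0.$$
In particular, admissibility is open in the uniform norm.

*Proof.* Normalize so that $P(\phi)=0$. An equilibrium state $\nu$ satisfies $P(q\phi)\ge-(q-1)h(\nu)$. So $\kappa>0$ forces $h(\nu)>\log\delta$.

Conversely, suppose $\kappa\le0$ for all $q>1$. An equilibrium state $\nu_q$ of $q\phi$ satisfies
$$h(\nu_q)+q\textstyle\int\phi\,d\nu_q\ge-(q-1)\log\delta,\qquad h(\nu_q)+\int\phi\,d\nu_q\le0.$$
Hence $\int\phi\,d\nu_q\ge-\log\delta$. By (T1), a limit as $q\downarrow1$ is an equilibrium state of $\phi$, and its entropy is at most $\log\delta$. ∎

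Let $W$ be a $p$-dimensional submanifold and $x\in W\cap U(n)$. Put $E_t=Df^t(T_xW)$. Call a time $t$ *$R$-bad* if $\|Df^{-j}|_{E_t}\|>R$ for some $0\le j\le t$. Let $b_n^R(x)$ be the number of $R$-bad times $t<n$.

**Proposition 4.3.** Let $\phi$ be admissible with $P(\phi)=0$, and let $\kappa$ be as in Lemma 4.2. For every $\gamma>0$ there are $R,r,C$ such that the following holds for every $W$, every $r$-cell $\sigma_0:Q\to W$ and every $n$.

There is a finite family of maps $\sigma:Q\to W$, with weights $w(\sigma)>0$, such that:

1. $\|D(f^t\sigma)\|\le1$ for $0\le t\le n$;
2. $\sum w(\sigma)\le Ce^{\gamma n}$;
3. each $x\in\sigma_0(Q)\cap U(n)$ lies in the image of some $\sigma$ with $w(\sigma)\ge\exp\big(\phi_n(x)+\kappa\,b^R_n(x)\big)$.

Note that $\kappa$ does not depend on $\gamma$.

*Proof.* We prove this with $6\gamma$ in place of $\gamma$. Choose $r$ and $\varepsilon$ as in (T4) and Lemma 4.1, with $\phi$ varying by at most $\gamma$ on $\varepsilon$-balls. Then take $L$ large and $R=p/\tau_L$.

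*One step.* To an $r$-cell $\sigma$ we attach two families of reparametrizations, called its children.

- Take a maximal $(L,\varepsilon)$-separated set $E\subset\sigma(Q)\cap U(L)$. For $y\in E$, the maps given by (T4) are *ordinary* children, with weight $e^{\phi_L(y)+\gamma L}$.
- Take a maximal $(L,\varepsilon)$-separated set $E'\subset\sigma\{J\sigma\le\tau_L\}\cap U(L)$. For $y\in E'$, the maps given by (T4) are *thin* children, with weight $e^{\phi_L(y)+\gamma L+\kappa L}$.

By (T1), $\sum_Ee^{\phi_L}\le e^{\gamma L}$. By Hölder's inequality, (T1) and Lemma 4.1,
$$\sum_{E'}e^{\phi_L}\le(\#E')^{1-1/q}\Big(\sum_{E'}e^{q\phi_L}\Big)^{1/q}\le Ce^{(2\gamma-\kappa)L}.$$
For large $L$, the total weight of the children is therefore at most $e^{6\gamma L}$.

*Iteration.* Fix $0\le s<L$. Cut $[0,n]$ at the times congruent to $s$ modulo $L$. On each full block, apply the construction to the current cell and multiply the weights. On the at most two incomplete blocks, use ordinary children for that length, at a constant cost. This gives maps $\sigma=\sigma_0\theta_1\cdots\theta_i$ satisfying (1) and (2).

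*Following a point.* Suppose that $x=\sigma(u)$ at the start $t$ of a full block, and that $t$ is $R$-bad, with witness $j$. The vectors $v_b=\partial_b(f^t\sigma)(u)$ lie in $E_t$, and satisfy $|v_b|\le1$ and $|Df^{-j}v_b|\le1$. Their components along the most expanded singular direction of $Df^{-j}|_{E_t}$ are therefore at most $1/R$. Since $\dim E_t=p$,
$$J(f^t\sigma)(u)\le p/R=\tau_L.$$
So $x$ can follow a thin child at bad times, and an ordinary child at other times. Up to a constant factor, its final weight is at least $\exp(\phi_n(x)+\kappa Lb^{(s)})$, where $b^{(s)}$ counts the bad times congruent to $s$.

For some $s$ we have $Lb^{(s)}\ge b_n^R(x)$. Take the union of the $L$ families, and multiply the weights by a constant. ∎

## 5. Strong positive recurrence

Let $\hat K$ be the bundle of $p$-planes over $K$. A measure $\nu$ with $\dim E^u=p$ has an *unstable lift* $\hat\nu$, its image under $x\mapsto(x,E^u(x))$. The set
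$$\mathcal B_R=\{(x,E)\in\hat K:\ \sup_{j\ge0}\|Df^{-j}|_E\|>R\}$$
is open.

Let $\phi,\kappa,\gamma,R$ be as in Proposition 4.3. We claim that every ergodic $\nu$ with $\dim E^u=p$ satisfies
$$h(\nu)+\int\phi\,d\nu+\kappa\,\hat\nu(\mathcal B_R)\le\gamma.\tag{5.1}$$
Let $W$ be a typical local unstable manifold. Apply Birkhoff's theorem with the supremum defining $\mathcal B_R$ truncated to $j\le j_0$, and let $j_0\to\infty$. This gives $\liminf b_n^R/n\ge\hat\nu(\mathcal B_R)$ almost everywhere on $W$.

Fix $a<\int\phi\,d\nu+\kappa\hat\nu(\mathcal B_R)$. Some cell contains a set $Y$ of positive conditional measure on which $\phi_n+\kappa b^R_n\ge an$ for all $n\ge n_1$. By Proposition 4.3, $Y$ is covered by $Ce^{(\gamma-a)n}$ maps $\sigma$. Each image contains $O(\varepsilon^{-m})$ points that are $(n,\varepsilon)$-separated. Now (T2) gives $h(\nu)\le\gamma-a$, which proves (5.1).

Let $\hat{\mathcal E}_\phi$ be the set of unstable lifts of the equilibrium states of $\phi$. It is well defined by Lemma 3.2, applied to ergodic components, and it is convex.

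**Lemma 5.1.** The set $\hat{\mathcal E}_\phi$ is compact. If $\nu_n$ are ergodic and $h(\nu_n)+\int\phi\,d\nu_n\to0$, then $\nu_n$ is hyperbolic with $\dim E^u=p$ for large $n$, and every limit of $\hat\nu_n$ lies in $\hat{\mathcal E}_\phi$.

*Proof.* We may assume $\nu_n\to\nu$. By (T1), $\nu$ is an equilibrium state and $h(\nu_n)\to h(\nu)>\log\delta$. So Lemma 3.2 applies to $\nu_n$.

Let $\nu'$ be a limit of $\hat\nu_n$. Since $\mathcal B_R$ is open, (5.1) gives $\nu'(\mathcal B_R)\le\gamma/\kappa$. As $\gamma$ is arbitrary, $\sup_j\|Df^{-j}|_E\|<\infty$ for $\nu'$-almost every $(x,E)$. Since $\nu$ is hyperbolic with $\dim E^u=p$, this forces $E=E^u(x)$.

Integrating (5.1) over ergodic components gives the same bound $\gamma/\kappa$ on all of $\hat{\mathcal E}_\phi$. The same argument then shows that this set is closed. ∎

**Proof of Theorem A(2) and Theorem D.** The function
$$\hat\nu\mapsto\inf_\ell\frac1\ell\int\log\|Df^{-\ell}|_E\|\,d\hat\nu$$
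is upper semicontinuous and negative on the compact set $\hat{\mathcal E}_\phi$. Apply this to $f$ and to $f^{-1}$. We find $\lambda>0$ such that no ergodic equilibrium state has an exponent in $[-3\lambda,3\lambda]$.

Fix $0<\varepsilon<\lambda$, and choose $\eta>0$ with $(\Gamma e^{2\lambda})^{8\eta}\le e^\varepsilon$. Let $\Lambda_n$ be the $(\lambda,\varepsilon)$-Pesin block with constant $n$. If the SPR condition fails for $\varepsilon$, there are $\nu_n$ as in Lemma 5.1 with $\nu_n(\Lambda_n)\le1/3$. We may assume that their unstable and stable lifts converge to those of an equilibrium state.

Consequently there is $\ell$ such that the set
$$Y=\{\|Df^{-\ell}|_{E^u}\|<e^{-2\lambda\ell},\ \ \|Df^\ell|_{E^s}\|<e^{-2\lambda\ell}\}$$
has $\nu_n(Y)>1-\eta$ for all large $n$.

Apply the maximal ergodic theorem to $f^{\pm\ell}$. For $x$ in a set of $\nu_n$-measure at least $1/2$, and for every $i$, at most $8\eta(i+1)$ of the points $f^{t\ell}x$ with $|t|\le i$ lie outside $Y$. For such $x$,
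$$\|Df^j|_{E^s(f^tx)}\|\le C_\ell\,e^{-2\lambda j}(\Gamma e^{2\lambda})^{8\eta(|t|+j)}\le C_\ell\,e^{-\lambda j+\varepsilon|t|},$$
and likewise for $E^u$. So $\nu_n(\Lambda_n)\ge1/2$ for large $n$, a contradiction. This proves the SPR property.

In particular, all ergodic equilibrium states charge one compact Pesin block. Nearby points of a block have transversally intersecting local invariant manifolds. So these measures lie in finitely many homoclinic classes. In case (IV), (T5) now gives finiteness. ∎

## 6. A single homoclinic class

From now on $f$ is holomorphic. For $x\in W\cap U(n)$, put $\hat x_t=(f^tx,E_t)$. Let $e_n(x)$ be the uniform probability measure on $\hat x_0,\dots,\hat x_{n-1}$. These measures live on the compact bundle of $p$-planes over $\overline U$.

### 6.1. Large deviations for volume

**Proposition 6.1.** For every open neighbourhood $\mathcal V$ of $\hat{\mathcal E}_0$ there are $r,C,c>0$ such that, for every $r$-cell $\sigma_0$ in every complex $p$-dimensional submanifold $W$,
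$$\operatorname{vol}f^n\{x\in\sigma_0(Q)\cap U(n):e_n(x)\notin\mathcal V\}\le Cd^ne^{-cn}.$$

*Proof.* By compactness, it suffices to find, for each probability measure $\nu'\notin\hat{\mathcal E}_0$, a neighbourhood $\mathcal O$ such that the bound holds for the points with $e_n(x)\in\mathcal O$. Limits of long empirical measures are invariant and carried by $\hat K$, so we may assume this of $\nu'$. Let $\nu$ be its projection to $K$.

In Proposition 4.3, each $f^n\sigma(Q)$ has volume at most one. So it suffices to choose $\phi$ and $\gamma$ for which these points have weight at least $C^{-1}d^{-n}e^{2\gamma n}$.

*Case $h(\nu)<\log d$.* By (T1), there is $\psi$ with $P(\psi)-\int\psi\,d\nu<\log d$. By convexity the same holds for $t\psi$, for $0<t\le1$. For small $t$, the potential $\phi=t\psi-P(t\psi)$ is admissible, and $\int\phi\,d\nu>-\log d$. Take $\gamma$ and $\mathcal O$ small.

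*Case $h(\nu)=\log d$.* Since $\nu'\ne\hat\nu$, we have $a:=\nu'(\bigcap_R\mathcal B_R)>0$. Take $\phi=-\log d$, $\gamma=\kappa a/4$, and the corresponding $R$. For some $j_0$, the open set where $\|Df^{-j}|_E\|>R$ for some $j\le j_0$ has $\nu'$-measure greater than $a/2$. This defines a neighbourhood $\mathcal O$ in which $b_n^R(x)\ge an/2-j_0$. ∎

### 6.2. Sizes of discs

For $\hat x=(x,E)$, put
$$a=\|(Df|_E)^{-1}\|,\qquad b=\|Df:T_xX/E\to T_{fx}X/DfE\|,$$
$$\Psi=-\log\max(4a,\,4b,\,8a^2b).$$
The function $\Psi$ is continuous. By Oseledets' theorem, after replacing $f$ by a large iterate we have
$$\int\Psi\,d\hat\mu>0.$$
Theorems A(1) and B follow from the same statements for an iterate, so we assume this inequality while proving them.

Fix holomorphic charts $\Phi_x:(T_xX,0)\to(X,x)$ with uniform bounds and $D\Phi_x(0)=\mathrm{id}$. Fix a small $\eta>0$. A *disc of size $\rho$* at $(x,E)$ is the image under $\Phi_x$ of the graph of a holomorphic map $\varphi:B_E(0,\rho)\to E^\perp$ with $\varphi(0)=0$, $D\varphi(0)=0$ and $\|D\varphi\|\le\eta$.

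**Lemma 6.2.** If $\eta$ is small and $\rho_*$ is much smaller, the following holds. The image of a disc of size $\rho\le\rho_*$ at $\hat x$ contains a disc of size $\min(\rho_*,\rho e^{\Psi(\hat x)})$ at $(fx,DfE)$. At every tangent plane of the original disc, $a$ and $b$ are at most $\frac12e^{-\Psi(\hat x)}$.

*Proof.* The last assertion follows from uniform continuity. For the first, put $s=\min(1,1/(4ab))$. On the ball of radius $s\rho$, Schwarz's lemma gives $\|D\varphi\|\le s\eta$.

Write the image of the graph over this ball as $(F_1(u),F_2(u))\in DfE\oplus(DfE)^\perp$. Then
$$\|DF_1-Df|_E\|\le C(\eta+\rho_*)\le\frac1{2a},\qquad\|DF_2\|\le bs\eta+Cs\rho_*\le2bs\eta.$$
So $F_1$ is injective, and its image contains the ball of radius $s\rho/(2a)\ge\rho e^\Psi$. The map $F_2\circ F_1^{-1}$ has slope at most $4abs\eta\le\eta$. ∎

Let $(W,\chi)$ be essential and $W_0=\operatorname{supp}\chi$. Decrease $\rho_*$ so that a compact subset of $W$ contains a disc of size $\rho_*$ at every point of $W_0$. For $x\in W_0\cap U(n)$, define
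$$\rho_0=\rho_*,\qquad\rho_{t+1}=\min(\rho_*,\rho_te^{\Psi(\hat x_t)}).$$
We obtain discs $\Delta_t(x)\subset f^tW$ of size $\rho_t$ at $\hat x_t$, with $f^{-1}\Delta_{t+1}\subset\Delta_t$. Summing the increments of $\log\rho_t$ gives
$$\|\Psi\|_\infty\cdot\#\{1\le t\le n:\rho_t=\rho_*\}\ge\sum_{t<n}\Psi(\hat x_t).\tag{6.1}$$

### 6.3. Proof of Theorem A(1)

Let $(W,\chi)$ be essential, and consider the measures $m_n=d^{-n}\chi^2[W]\wedge f^{n*}\Theta$. Their masses tend to $c$. By (2.3), $f^t_*m_n\to c\mu$ as $t\to\infty$ and $n-t\to\infty$.

Fix a large $j$, and let $m'_n$ be the restriction of $m_{n+j}$ to $f^{-n}(U)$. For large $n$ it has mass at least $c/2$. It is carried by $U(n)$, and is bounded by $Cd^{-n}f^{n*}\omega^p|_W$.

Let $\hat m$ be a limit of $\int e_n(x)\,dm'_n(x)$. Its projection to $K$ is invariant and bounded by $c\mu$, so it equals $c'\mu$ with $c'>0$. By Proposition 6.1, $\hat m/c'$ lies in the compact convex set $\hat{\mathcal E}_0$. Hence $\hat m=c'\hat\mu$.

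Now keep in $e_n(x)$ only the times with $\rho_t=\rho_*$. By (6.1), a further limit is a nonzero measure bounded by $c'\hat\mu$. So for $y$ in a set of positive $\mu$-measure, $(y,E^u(y))$ is a limit of centres of discs of size $\rho_*$ contained in forward images of $W$. By Montel's theorem, a subsequence of these discs converges to a disc through $y$ tangent to $E^u(y)$. Hence some $f^tW$ meets $W^s_{\rm loc}(y)$ transversally.

Let $\nu$ be ergodic with $h(\nu)>\log\delta$. By Lemma 3.2, the above applies to the local unstable manifold of $\nu$-almost every $x$. Choose $x$ and $y$ in the supports of the restrictions of $\nu$ and $\mu$ to Pesin blocks. Local manifolds vary continuously on blocks, so the transverse intersection persists for pairs in a product of sets of positive measure. The same argument for $f^{-1}$ gives the opposite intersection. ∎

### 6.4. Proof of Theorem A(3)

Return to the original map. Let $\mathcal X$ be the Borel homoclinic class of $\mu$ for $\tilde f$. By Lemma 3.1, every ergodic measure on $\mathcal X$ is carried by $K$. By Theorem A(1), every ergodic measure on $K$ of entropy greater than $\log\delta$ is carried by $\mathcal X$.

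So an admissible Hölder potential, extended to the closed model, has the same pressure and the same equilibrium states on $\mathcal X$ as on $K$. By Theorem A(2), (T5) applies. The period is one because $\mu$ is mixing. Analyticity of the pressure on $K$ follows because admissibility is open.

Finally, $\mu$ and the equilibrium state of $\phi$ lift to a common irreducible Markov shift coding $\mathcal X$ [BCS1, §1.6 and §3]. The lifts are equilibrium states of Hölder potentials, so they have full support. The two measures therefore have the same support. ∎

## 7. Laminarity

We keep the notation of §6.2. An essential pair $(W,\chi)$ exists, by Lemma 3.2 applied to $\mu$. We now know that $\hat{\mathcal E}_0=\{\hat\mu\}$. Distances in $f^tW$ are intrinsic.

All the discs $\Delta_t(x)$ lie in a part of $f^tW$ of volume $O(d^t)$, by Proposition 2.3 with a larger cut-off. Consequently:

(∗) A $\rho/8$-separated set of points $f^tx$ with $\rho_t(x)\ge\rho$ has at most $C\rho^{-2p}d^t$ elements.

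**Proposition 7.1.** There is $\alpha>0$ such that, for all $n$ and all $\rho\le\rho_*$,
$$\operatorname{vol}f^n\{x\in W_0\cap U(n):\rho_n(x)<\rho\}\le C\rho^\alpha d^n.$$

*Proof.* For such an $x$, let $t<n$ be the last time with $\rho_t=\rho_*$. Then
$$\sum_{t\le i<n}\Psi(\hat x_i)=\log(\rho_n/\rho_*)<0,\qquad n-t\ge\frac{\log(\rho_*/\rho)}{\|\Psi\|_\infty}.$$
By (∗) and the Cauchy estimates, the points $f^tx$ with $\rho_t=\rho_*$ are covered by $O(d^t)$ $r$-cells in $f^tW$. Apply Proposition 6.1 to each of them, for $n-t$ iterates, with $\mathcal V=\{\nu':\int\Psi\,d\nu'>0\}$. The points with a given $t$ contribute at most $Cd^t\cdot d^{n-t}e^{-c(n-t)}$. Sum over $t$. ∎

**Proof of Theorem B.**

*Step 1: decomposition at time $n$.* Put $r_j=2^{-j}\rho_*$. For each $j\ge0$, choose a maximal $r_j/8$-separated subset of
$$\{f^nx:\ x\in W_0\cap U(n),\ \rho_n(x)\ge r_j\}.$$
Call its elements the centres of generation $j$. By (∗), there are at most $C_jd^n$ of them.

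List the centres $z_i$ by increasing generation. If $z_i$ has generation $j$, let $Z_i\subset f^nW$ be the disc of size $r_j$ at $z_i$, and put
$$\xi_i=\min\big(1,(2-8\operatorname{dist}(\cdot,z_i)/r_j)^+\big),$$
$$\psi_i=(\chi^2\circ f^{-n})\big(\max_{i'\le i}\xi_{i'}-\max_{i'<i}\xi_{i'}\big).$$
The function $\psi_i\ge0$ is supported in the half-size subdisc of $Z_i$. By Proposition 7.1, the current
$$d^{-n}\Big(S_n-\sum_{\text{generation}\le j}\psi_i[Z_i]\Big)\tag{7.1}$$
is positive and has mass $O(2^{-\alpha j})$ on $U$, uniformly in $n$.

If $\rho_n\ge r_j$, then $\exp(-\sum_{n-l\le t<n}\Psi(\hat x_t))\le2^j$ for all $l\le n$. Let $Z$ be a disc of generation $j$, let $y\in Z$, and let $v\in T_yX$. The last assertion of Lemma 6.2 gives
$$\|Df^{-l}|_{T_yZ}\|\le2^{j-l},\qquad|Df^{-l}v|\ge2^{l-j}\operatorname{dist}(v,T_yZ).\tag{7.2}$$
In particular, the Lipschitz constant of $\psi_i$ on $Z_i$ is bounded in terms of $j$ alone.

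*Step 2: passage to the limit.* Parametrize the discs by the unit ball. By Montel and Arzelà–Ascoli, the pairs $(Z_i,\psi_i)$ of generation $j$ lie in a compact metric space on which $(Z,\psi)\mapsto\psi[Z]$ is continuous. Give each pair mass $d^{-n}$. The resulting measures have mass at most $C_j$. Along a diagonal subsequence they converge to measures $m_j$. By (7.1) and Proposition 2.3,
$$cT^-=\sum_j\int\psi[Z]\,dm_j(Z,\psi)\quad\text{on }U.$$
The generations beyond $j$ carry mass $O(2^{-\alpha j})$. The limit discs satisfy (7.2) for all $l\ge0$. The identity $\psi[Z]=\int_0^\infty[Z\cap\{\psi>s\}]\,ds$ removes the weights.

*Step 3: limit discs do not cross.* Let $Z,Z'$ be limit discs and $y\in Z\cap Z'$. By (7.2), $T_yZ=T_yZ'$. So near $y$ they are graphs over the same plane.

Suppose their germs differ. Restricting to a complex line in that plane, we find holomorphic curves $\iota$ in $Z$ and $\iota'$ in $Z'$, both through $y$, with
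$$\iota(u)-\iota'(u)=u^qv+O(u^{q+1}),\qquad v\notin T_yZ.$$
By the first inequality of (7.2), for large $l$ the curves $f^{-l}\iota$ and $f^{-l}\iota'$ send a fixed disc into a small chart at $f^{-l}y$. In that chart their difference is $u^qDf^{-l}v+O(u^{q+1})$. The Cauchy estimates show that $Df^{-l}v$ is bounded. This contradicts the second inequality of (7.2). So $Z$ and $Z'$ coincide near $y$.

*Step 4: the whole domain.* In cases (I) and (II), the open sets $f^l(U)$ cover the support of $T^-$ in $D$, respectively in $\mathbb C^k$. On $f^l(U)$ we have $T^-=d^{-l}f^l_*(T^-|_U)$. Glue these representations with a partition of unity, and remove the weights as before. The new pieces satisfy (7.2) locally, with other constants, so Step 3 applies to them.

The statement for $T^+$ follows by inversion. ∎

## 8. Periodic points

We use three results from symbolic dynamics. For a countable Markov shift $\Sigma$, let $\Sigma^\#$ be the set of sequences in which some symbol recurs infinitely often in the past, and some symbol does so in the future. A coding $\pi$ is *Bowen* if there is a reflexive symmetric relation $\sim$ on the symbols, each symbol being related to finitely many others, such that on $\Sigma^\#$
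$$\pi x=\pi y\iff x_i\sim y_i\ \text{ for all }i.$$

**(S1)** [BCS3] An SPR Borel homoclinic class has a Hölder coding $\pi$ by an irreducible SPR Markov shift $\Sigma$ of the same entropy. The coding is finite-to-one on $\Sigma^\#$, and it sends ergodic measures to hyperbolic measures of the class. It comes from the construction of Sarig and Ben Ovadia, and is Bowen; see [Bu3].

An irreducible shift of finite entropy is SPR exactly when some finite set of symbols has measure bounded below for all ergodic measures of nearly maximal entropy [BCS3].

**(S2)** [Bu3, §3] For $N\ge1$, the *Bowen quotient* $\Sigma_N$ is a Markov shift whose symbols are the sets of $N$ pairwise related symbols. Each of its paths consists of $N$ paths of $\Sigma$. The induced coding is Hölder, finite-to-one and Bowen. Outside a set that is null for all invariant measures, a point with $r$ preimages in $\Sigma^\#$ has $\binom rN$ preimages in $\Sigma_N^\#$.

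**(S3)** [VJ] Consider an aperiodic irreducible SPR shift of entropy $\log d$, with measure of maximal entropy $\mu'$, and fix a symbol $a$. The number of loops of length $n$ at $a$ is $d^n\mu'[a](1+O(\theta^n))$ for some $\theta<1$. The cylinder given by a loop of length $l$ at $a$ has measure $\mu'[a]d^{-l}$. The entrance time to $[a]$ has an exponential tail.

**Proof of Theorem C.** The value of $\theta<1$ may increase from line to line.

*Step 1: a coding that is injective almost everywhere.* By §6.4, (S1) applies to $\mathcal X$. Let $N$ be the number of preimages of $\mu$-almost every point. Then $\mu$-almost every point has exactly one preimage in $\Sigma_N^\#$. Let $\Sigma'$ be the irreducible component of $\Sigma_N$ carrying the lift $\mu'$ of $\mu$, and let $\pi'$ be its coding. The measure $\mu'$ has maximal entropy. It is mixing, so $\Sigma'$ is aperiodic.

The shift $\Sigma'$ is SPR. Indeed, choosing one of the $N$ paths at random turns an ergodic measure on $\Sigma'$ into a measure on $\Sigma$ whose ergodic components have the same entropy. Also, a finite set of symbols of $\Sigma$ meets only finitely many symbols of $\Sigma'$. So the criterion in (S1) passes from $\Sigma$ to $\Sigma'$.

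*Step 2: injectivity on periodic points.* This is the classical magic word argument. Let $x$ be $\mu'$-typical. By compactness and the local finiteness of $\sim$, there is a word $w=x_{-l}\dots x_l$ such that every path related to $w$ letter by letter has central symbol $x_0$.

Suppose that $z\ne z'$ are periodic, that $\pi'z=\pi'z'$, and that $z$ contains $w$. Then $z$ and $z'$ agree at the centre of each occurrence of $w$ in $z$. This gives two distinct finite paths that have the same endpoints and are related letter by letter. A typical sequence contains the first path. Replacing it by the second produces another preimage of the same point, which is impossible.

So $\pi'$ is injective on periodic sequences containing $w$. Passing to a higher block presentation, we may assume that $w$ is a symbol $a$.

*Step 3: counting.* Put $s=\lfloor n/5\rfloor$. For $x\in\Sigma'$, let $i$ and $j$ be the least integers $\ge s$ with $x_{-i}=a$ and $x_j=a$. Consider the cylinders $\mathcal C=[x_{-i}\dots x_j]$ with $i,j\le2s$.

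These cylinders are disjoint. By (S3), their total measure is $1-O(\theta^n)$. The sequences of period $n$ in $\mathcal C$ correspond to the loops of length $n-i-j\ge n/5$ at $a$. So their number is
$$d^n\mu'(\mathcal C)(1+O(\theta^n)).$$
Since $\pi'$ is Hölder, the image of $\mathcal C$ has diameter $O(\theta^n)$.

Let $P_n$ be the image of all these periodic sequences. By Step 2 their images are distinct, and the estimate of Theorem C follows. By (S1) and Lemma 3.1, the points of $P_n$ are saddle points of $f$. They lie in $\operatorname{supp}\mu$, because $\mu'$ has full support.

*Step 4: the remaining points.* It suffices to check that a finite fixed point set of $f^n$ has total multiplicity $d^n(1+O(\theta^n))$.

In case (II) the total is $d^n$ [S]. In case (III), use the Lefschetz formula and the bound $\sqrt{d_rd_s}$ for the spectral radius of $f^*$ on $H^{r,s}$ [D].

In case (I), write the points of the graph of $f^n$ as $(z,w,z',w')$, and fix $(z_0,w_0)\in M''\times N''$. For $0\le t\le1$, consider the equations
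$$z'=(1-t)z_0+tz,\qquad w=(1-t)w_0+tw'.$$
By convexity, their solutions stay in a compact part of the graph. So the number of solutions, with multiplicity, does not depend on $t$. At $t=0$ it is the main degree $d^n$, and at $t=1$ it counts the fixed points. ∎

## References

[BLS] E. Bedford, M. Lyubich, J. Smillie, *Polynomial diffeomorphisms of $\mathbb C^2$ IV*, Invent. Math. 112 (1993); *Distribution of periodic points of polynomial diffeomorphisms of $\mathbb C^2$*, Invent. Math. 114 (1993).

[BBR] F. Bianchi, S. Boymurodov, K. Rakhimov, *Convergence towards Green currents and supports of measures of large entropy on Kähler manifolds*, arXiv:2606.08746.

[BD] F. Bianchi, T.-C. Dinh, *Every complex Hénon map is exponentially mixing of all orders and satisfies the CLT*; *Exponential mixing of all orders and CLT for automorphisms of compact Kähler manifolds*; *Equilibrium states of endomorphisms of $\mathbb P^k$: spectral stability and limit theorems*.

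[BDR1] F. Bianchi, T.-C. Dinh, K. Rakhimov, *Hölder continuity and laminarity of the Green currents for Hénon-like maps*, arXiv, July 2024.

[BDR2] F. Bianchi, T.-C. Dinh, K. Rakhimov, *Monotonicity of dynamical degrees for Hénon-like and polynomial-like maps*, Trans. Amer. Math. Soc. (2024).

[Bo] S. Boymurodov, *On the support of measures of large entropy for Hénon–Sibony maps*, arXiv:2606.08754.

[BLT] D. Burguet, G. Liao, Y. Tong, *Entropic continuity of Lyapunov exponents in arbitrary dimension*, arXiv:2611.34165.

[Bu1] J. Buzzi, *Intrinsic ergodicity of smooth interval maps*, Israel J. Math. 100 (1997).

[Bu2] J. Buzzi, *Dimensional entropies and semi-uniform hyperbolicity*, arXiv:1102.0612.

[Bu3] J. Buzzi, *The degree of Bowen factors and injective codings of diffeomorphisms*, arXiv:1807.04017.

[BCS1] J. Buzzi, S. Crovisier, O. Sarig, *Measures of maximal entropy for surface diffeomorphisms*, Ann. of Math. 195 (2022).

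[BCS2] J. Buzzi, S. Crovisier, O. Sarig, *Continuity properties of Lyapunov exponents for surface diffeomorphisms*, Invent. Math. 230 (2022).

[BCS3] J. Buzzi, S. Crovisier, O. Sarig, *Strong positive recurrence and exponential mixing for diffeomorphisms*, arXiv:2501.07455.

[C] S. Cantat, *Dynamique des automorphismes des surfaces K3*, Acta Math. 187 (2001).

[DL] A. Delplanque, H. Li, *Strong positive recurrence for strongly entropy expanding maps*, arXiv:2610.29814.

[dT] H. de Thélin, *Sur les exposants de Lyapounov des applications méromorphes*, Invent. Math. 172 (2008).

[dTD] H. de Thélin, T.-C. Dinh, *Dynamics of automorphisms on compact Kähler manifolds*, Adv. Math. 229 (2012).

[dTDK] H. de Thélin, T.-C. Dinh, L. Kaufmann, *Quantitative dynamics of complex Hénon maps*, arXiv:2609.36105.

[D] T.-C. Dinh, *Suites d'applications méromorphes multivaluées et courants laminaires*, J. Geom. Anal. 15 (2005).

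[DNS] T.-C. Dinh, V.-A. Nguyên, N. Sibony, *Dynamics of horizontal-like maps in higher dimension*, Adv. Math. 219 (2008).

[DS1] T.-C. Dinh, N. Sibony, *Geometry of currents, intersection theory and dynamics of horizontal-like maps*, Ann. Inst. Fourier 56 (2006).

[DS2] T.-C. Dinh, N. Sibony, *Super-potentials of positive closed currents, intersection theory and dynamics*, Acta Math. 203 (2009).

[DS3] T.-C. Dinh, N. Sibony, *Super-potentials for currents on compact Kähler manifolds and dynamics of automorphisms*, J. Algebraic Geom. 19 (2010).

[DS4] T.-C. Dinh, N. Sibony, *Equidistribution of saddle periodic points for Hénon-type automorphisms of $\mathbb C^k$*, arXiv:1403.0070.

[Du] R. Dujardin, *Hénon-like mappings in $\mathbb C^2$*, Amer. J. Math. 126 (2004).

[G1] M. Gromov, *On the entropy of holomorphic maps*, Enseign. Math. 49 (2003).

[G2] M. Gromov, *Entropy, homology and semialgebraic geometry*, Astérisque 145–146 (1987).

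[Ku] K. Kurdyka, *On a subanalytic stratification satisfying a Whitney property with exponent 1*, Lecture Notes in Math. 1524 (1992).

[LY] F. Ledrappier, L.-S. Young, *The metric entropy of diffeomorphisms I, II*, Ann. of Math. 122 (1985).

[LuY] C. Luo, D. Yang, *Strong positive recurrence for potential and exponential mixing of equilibrium states of surface diffeomorphisms*, arXiv:2602.04275.

[LZ1] M. Luo, Q. Zhou, *Equidistribution of saddle periodic points for Hénon-like maps*, arXiv:2502.20103.

[LZ2] M. Luo, Q. Zhou, *Equidistribution of saddle periodic points for automorphisms on compact Kähler manifolds*, arXiv:2609.30204.

[LZ3] M. Luo, Q. Zhou, *Measures of maximal entropy for meromorphic maps on compact Kähler manifolds*, arXiv:2610.28617.

[N] S. Newhouse, *Continuity properties of entropy*, Ann. of Math. 129 (1989).

[S] N. Sibony, *Dynamique des applications rationnelles de $\mathbb P^k$*, Panor. Synthèses 8 (1999).

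[UZ] M. Urbański, A. Zdunik, *Equilibrium measures for holomorphic endomorphisms of complex projective spaces*, Fund. Math. 220 (2013).

[VJ] D. Vere-Jones, *Geometric ergodicity in denumerable Markov chains*, Quart. J. Math. 13 (1962).

[Y] Y. Yomdin, *Volume growth and entropy*, Israel J. Math. 57 (1987).

[Z] Y. Zang, *Entropies and volume growth of unstable manifolds*, Ergodic Theory Dynam. Systems 42 (2022).
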